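\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{mathtools,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\G}{\mathrm{G}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\AH}{\mathrm{AH}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}

\begin{document}

\title{Compact \( \G_2 \)-manifolds from trivalent graphs}
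\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a new construction of compact manifolds with holonomy \( \G_2 \). The input is a balanced trivalent graph in a flat four-dimensional orbifold, subject to a homological condition and three period conditions. The resulting metrics collapse to the orbifold along three-tori and are modelled on the toric \( \G_2 \) ansatz of Madsen and Swann. The second Betti number of the manifold counts the cycles of the graph, and the third is determined by its deformations. One explicit graph gives a simply-connected example with \( (b_2,b_3)=(37,22) \). This lies outside the range of Joyce's examples and is not homotopy equivalent to any twisted connected sum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A K3 surface has no Killing fields, yet the Gibbons--Hawking ansatz describes some of its Ricci-flat metrics very accurately. Following a picture of Sen~\cite{Sen}, Foscolo~\cite{Foscolo} applied the ansatz over a punctured three-torus, divided by an involution, and completed the metric near the fixed points with gravitational instantons such as the Atiyah--Hitchin manifold. The circle symmetry survives approximately, and the geometry is governed by a finite configuration of points.

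Madsen and Swann~\cite{MS} found the \( \G_2 \) counterpart of the ansatz. A three-torus acts, the orbit space has dimension four, and the points are replaced by a trivalent graph with straight edges of rational slope. Exact symmetry of this kind is impossible on a compact manifold with holonomy \( \G_2 \). The compact examples in the literature come from two other sources: resolutions of orbifolds~\cite{Joyce96,Joyce,JK}, and twisted connected sums and their variants~\cite{Kovalev,CHNP,Nordstrom}. Collapse along circles has produced many non-compact examples~\cite{FHN1,FHN3}, and its use in the compact setting is proposed in~\cite{FHN2}. One would like to know whether the graphs of toric \( \G_2 \) geometry can serve as data for compact manifolds. We show that they can.

The toric equations are non-linear, so solutions cannot be superposed. In~\S\ref{sec:ansatz} we observe that a solution of the \emph{linearised} equations nevertheless determines a three-form and a four-form which are exactly closed, extend smoothly over the edges of the graph, and are Hodge dual up to a quadratic error. We also recall three exact local models. These are built from Taub--NUT space, the Atiyah--Hitchin manifold and Li's Taub--NUT type metric on \( \bC^3 \)~\cite{Li}.

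In~\S\ref{sec:graphs} we introduce a flat orbifold \( B=T^4/\bZ_2^3 \), singular along six circles, and define \emph{admissible} graphs \( \Gamma\subset B \). Locally these are the graphs of~\cite{MS}. Globally we prescribe a homology class and require three periods to vanish.

Our main result, proved in \S\ref{sec:gluing} and~\S\ref{sec:topology}, is that every admissible graph \( \Gamma \) determines a compact seven-manifold \( M_\Gamma \) with a family of metrics of holonomy equal to \( \G_2 \) that collapse to~\( B \). The Betti numbers are
\begin{equation*}
b_2(M_\Gamma)=b_1(\Gamma),\qquad b_3(M_\Gamma)=4+b_0(\Gamma)+d(\Gamma),
\end{equation*}
where \( d(\Gamma) \) counts infinitesimal admissible deformations; see Theorems~\ref{thm:existence} and~\ref{thm:topology}. The analysis is short because the base has dimension four. In this dimension the quadratic error is almost bounded in \( L^2 \), and a single Hodge decomposition on a flat torus brings the problem within reach of Joyce's perturbation method.

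Examples are given in~\S\ref{sec:examples}. Twelve disjoint circles give the Betti numbers \( (12,43) \) of Joyce's first example. Non-planar graphs give \( (16,15) \), \( (26,13) \) and \( (37,22) \). The examples tabulated in~\cite{Joyce} have \( b_2\leqslant28 \), and we prove that no twisted connected sum has Betti numbers \( (37,22) \). To our knowledge this pair has not been obtained by any other method. We have not attempted to enumerate admissible graphs.

Related pictures occur in physics. Kachru and McGreevy~\cite{KM} interpret Joyce's first example through orientifolds, and Aganagic and Vafa~\cite{AV} describe non-compact \( \G_2 \) geometries by webs in three dimensions. Our period conditions are of Abel--Jacobi type, compare \cite{Hitchin,Zharkov}. General closed \( \G_2 \)-structures with \( T^3 \)-symmetry are studied in~\cite{YZ}.

\section{The linearised toric ansatz}
\label{sec:ansatz}

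Give \( \bR^4 \) Euclidean coordinates \( (\nu_1,\nu_2,\nu_3,\mu) \) and the orientation \( d\mu\,d\nu_{123} \). We usually omit wedge signs. Repeated indices \( a,b,c,p,q \) are summed from \( 1 \) to~\( 3 \), the triple \( (ijk) \) is a cyclic permutation of \( (123) \), and \( \partial_a=\partial/\partial\nu_a \). For a \( \G_2 \)-structure \( \varphi \) we write \( \Theta(\varphi) \) for its dual four-form.

\subsection{Two closed forms}

Let \( \theta=(\theta_1,\theta_2,\theta_3) \) be a connection on a principal bundle with group \( T^3=\bR^3/2\pi\bZ^3 \) over an open subset of \( \bR^4 \). Put \( n_i=d\nu_jd\nu_k \) and \( \vartheta_i=\theta_j\theta_k \), and consider
\begin{equation}
\label{eq:forms}
\begin{split}
\varphi&=-D\,d\nu_{123}+H_{ab}\,d\mu\,d\nu_a\theta_b+\vartheta_ad\nu_a,\\
\psi&=\theta_{123}d\mu-V_{ab}\,n_a\vartheta_b+K_{ab}\,d\mu\,\theta_an_b.
\end{split}
\end{equation}
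Suppose \( V \) is symmetric and positive definite, and \( D=\det V \), \( H=\adj V \), \( K=(\det V)1 \). Then \( \varphi \) is a \( \G_2 \)-structure and \( \psi=\Theta(\varphi) \), by~\cite[\S3]{MS}.

We use a truncation of these coefficients. For a symmetric matrix of functions~\( v \), let \( \varphi[v] \) and \( \psi[v] \) be the forms~\eqref{eq:forms} with
\begin{equation*}
\begin{gathered}
V=1+v,\qquad H=(1+\tr v)1-v,\\
D=1+\tr v+\tr\adj v,\qquad K=(1+\tr v)1+\adj v.
\end{gathered}
\end{equation*}
These differ from the exact coefficients by terms linear in \( \adj v \) and \( \det v \). Hence
\begin{equation}
\label{eq:quadratic}
\Theta(\varphi[v])-\psi[v]=O(\abs v^2)\quad\text{as \( v\to0 \),}
\end{equation}
and the left-hand side is zero when \( v \) has rank one and \( V>0 \). The forms are invariant under simultaneous rotations of \( \nu \), \( \theta \) and \( v \), and under \( (\mu,\theta)\mapsto(-\mu,-\theta) \).

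\begin{proposition}
\label{prop:closed}
Suppose that \( \partial_av_{ab}=0 \) and that \( d\theta_b \) equals
\begin{equation*}
F_b(v)\coloneqq{*d}(v_{ab}\,d\nu_a).
\end{equation*}
Then \( \varphi[v] \) and \( \psi[v] \) are closed.
\end{proposition}

\begin{proof}
As \( v \) is symmetric and divergence-free, we have \( \varepsilon_{apq}\partial_pv_{qb}=-\varepsilon_{bpq}\partial_pH_{qa} \). Thus
\( F_b=\varepsilon_{bpq}\partial_pH_{qa}\,d\nu_ad\mu+\partial_\mu v_{ab}\,n_a \),
which gives the linear identity
\begin{equation}
\label{eq:exact}
\varepsilon_{abc}\,d\nu_aF_b=d(H_{ac}\,d\mu\,d\nu_a).
\end{equation}
This cancels the terms of \( d\varphi[v] \) containing~\( \theta \). The terms of \( d\psi[v] \) containing \( \vartheta \) cancel directly, and we are left with
\begin{align*}
d\varphi[v]&=(H_{ab}\partial_\mu v_{ab}-\partial_\mu D)\,d\mu\,d\nu_{123},\\
d\psi[v]&=(V_{ab}\partial_cH_{ab}-V_{ab}\partial_bH_{ac}-\partial_bK_{cb})\,d\mu\,d\nu_{123}\theta_c.
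\end{align*}
Write \( s_1=\tr v \) and \( s_2=\tr\adj v=\frac12(s_1^2-\tr v^2) \). Then \( H_{ab}\,dv_{ab}=d(s_1+s_2) \), so the first expression vanishes. For the second, we have \( V_{ab}\,dH_{ab}=d(2s_1+s_2) \) and \( V_{ab}\partial_bH_{ac}=\partial_b(HV)_{cb} \). Since \( \adj v=v^2-s_1v+s_21 \), we find \( HV+K=(2+2s_1+s_2)1 \), so this expression vanishes too.
\end{proof}

For divergence-free \( v \) one has \( dF_b={*\Delta}(v_{ab}d\nu_a) \), where \( \Delta \) is the non-negative flat Laplacian. So the hypothesis requires \( v \) to be harmonic.

\subsection{Behaviour along a line}

Let \( r \) be the distance to the \( \nu_3 \)-axis. Regard \( (\mu,\nu_1,\nu_2) \) as the quadratic Hopf map \( \bC^2\to\bR^3 \), and let \( \theta_H \) be the standard connection on \( \bC^2\setminus\{0\} \), with \( d\theta_H={*_3d}(1/2r) \).

\begin{lemma}
\label{lem:smooth}
Let \( I \) be an interval of the \( \nu_3 \)-axis and \( m \) a non-zero constant. On \( I\times T^2\times(\bC^2\setminus\{0\}) \), suppose that \( v=h\,e_3\otimes e_3+w \) with \( h=m/2r \), and that \( w \), \( \theta_1 \), \( \theta_2 \) and \( \theta_3-m\theta_H \) are smooth across \( r=0 \). Then \( \varphi[v] \) and \( \psi[v] \) extend smoothly across \( r=0 \), and are polynomials in these smooth data with smooth coefficients.
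\end{lemma}

\begin{proof}
The forms
\begin{equation*}
\varpi_0=\theta_3d\mu-h\,d\nu_1d\nu_2,\quad
\varpi_1=\theta_3d\nu_1-h\,d\nu_2d\mu,\quad
\varpi_2=\theta_3d\nu_2-h\,d\mu\,d\nu_1
\end{equation*}
are smooth, because for \( \theta_3=m\theta_H \) they are multiples of the flat K\"ahler forms of~\( \bC^2 \). Let \( V^0,H^0,K^0 \) be the coefficients belonging to~\( w \), and let \( \varphi^0,\psi^0 \) be \( \varphi[w],\psi[w] \) with the terms containing \( \theta_3 \) deleted. Expanding gives
\begin{align*}
\varphi[v]&=\varphi^0+H^0_{a3}\,d\nu_a\varpi_0+\theta_2\varpi_1-\theta_1\varpi_2,\\
\psi[v]&=\psi^0+(\vartheta_3-K^0_{3b}n_b)\varpi_0+\tfrac12\varpi_0^2+\theta_1\Xi_2-\theta_2\Xi_1,
\end{align*}
where \( \Xi_b=V^0_{1b}\,d\nu_3\varpi_2-V^0_{2b}\,d\nu_3\varpi_1+V^0_{3b}\,d\nu_2\varpi_1 \).
\end{proof}

\subsection{Exact models}
\label{sec:models}

We need three torsion-free structures \( (\varphi_*,\psi_*) \) of bounded geometry. Each comes with a harmonic matrix \( v_* \) and a connection \( \theta_* \) of curvature \( F(v_*) \). Away from a core, each satisfies
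\begin{equation}
\label{eq:model}
\varphi_*=\varphi[v_*]+d\beta,\qquad\psi_*=\psi[v_*]+d\beta'.
\end{equation}

\subsubsection*{Edges}

Let \( u\in\bZ^3 \) be primitive, let \( r \) be the distance to a line in the \( \nu \)-direction~\( u \), and put \( v_*=u\otimes u/(2\abs ur) \). The Chern class on a linking sphere is \( \pm u \), so collapsing the circle generated by \( u \) gives the manifold \( \bR\times T^2\times\bC^2 \). After a rotation, Lemma~\ref{lem:smooth} applies with \( m=\abs u \). Since \( v_* \) has rank one, \( \varphi[v_*] \) is torsion-free. It is locally the product of \( \bR^3 \) and Taub--NUT space, and \( \beta=\beta'=0 \).

\subsubsection*{Fixed lines}

For \( v_*=-(2/r)\,e_3\otimes e_3 \) and \( r>2 \), the structure \( \varphi[v_*] \) is the product of \( \bR\times T^2 \) and the Gibbons--Hawking space with potential \( 1-2/r \). The latter has a free involution that covers \( -1 \) on \( \bR^3 \) and reverses~\( \theta_3 \). The quotient is an exterior region in \( \bC^2/Q_8 \), where \( Q_8 \) is the quaternion group.

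This quotient is the asymptotic model of the Atiyah--Hitchin manifold~\( \AH \). We use the following facts, see \cite{AH} and~\cite[\S3]{Foscolo}. The manifold \( \AH \) is complete hyperK\"ahler and retracts to \( \bR\bP^2 \). Its K\"ahler forms differ from those of the model by differentials of one-forms whose \( k \)th derivatives are \( O(r^{-2-k}) \). The end of its universal cover is connected and again fibres over an exterior region of \( \bR^3/\pm1 \), with connected fibres. We take the product structure on \( \bR\times T^2\times\AH \). Then \eqref{eq:model} holds for large \( r \), with \( \abs{\nabla^k(\beta,\beta')}=O(r^{-2-k}) \).

\subsubsection*{Vertices}

Let \( u_1+u_2+u_3=0 \), where \( u_1,u_2 \) are part of a basis of~\( \bZ^3 \). Let \( v_* \) be the Newton potential on \( \bR^4 \) of the three rays \( \bR_{\geqslant0}u_i \) with densities \( 2\pi\,u_i\otimes u_i/\abs{u_i} \). It is divergence-free because the \( u_i \) sum to zero. Write \( \rho \) for the distance to the vertex, and \( \ell \) for one plus the distance to the rays.

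Rotate so that the \( u_i \) are orthogonal to~\( e_1 \). Then \( \theta_1 \) is closed. The torus bundle, with its degenerate orbits added, is \( (\bR\times Y)/\bZ \). Here \( Y\to\bR^4 \) carries an action of the two-torus generated by the~\( u_i \), and \( \bZ \) acts by a translation combined with an element of this torus. We have
\begin{equation}
\label{eq:su3}
\varphi[v_*]=\theta_1\omega+\re\Omega,\qquad\psi[v_*]=\tfrac12\omega^2-\theta_1\im\Omega,
\end{equation}
where
\begin{align*}
\omega&=(1+\tr v_*)\,d\mu\,d\nu_1+\theta_2d\nu_3-\theta_3d\nu_2,\\
\Omega&=\bigl(\theta_2-i(V_{23}d\nu_2-V_{22}d\nu_3)\bigr)\bigl(\theta_3-i(V_{33}d\nu_2-V_{23}d\nu_3)\bigr)(d\nu_1-i\,d\mu).
\end{align*}
Up to a linear change of coordinates, \( (\omega,\Omega) \) is Li's first order ansatz, for which he proves the following.

\begin{theorem}[{Li~\cite[Ch.~2]{Li}}]
\label{thm:Li}
The space \( Y \) is equivariantly homeomorphic to \( \bC^3 \), in such a way that \( \Omega \) is a constant multiple of the standard volume form. Given \( \delta>0 \) and \( k_0 \), there is a complete invariant K\"ahler form \( \omega_Y \) on \( \bC^3 \) with \( \omega_Y^3=\frac{3i}4\Omega\wedge\overline\Omega \) such that, outside a compact set, \( \omega_Y=\omega+d\lambda_Y \) for an invariant one-form satisfying
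\begin{equation*}
\abs{\nabla^k\lambda_Y}=O(\rho^{\delta-1}\ell^{-k}),\qquad k\leqslant k_0.
\end{equation*}
\end{theorem}

Replacing \( \omega \) by \( \omega_Y \) in~\eqref{eq:su3} gives our third model. It satisfies~\eqref{eq:model} with \( \beta=-\theta_1\lambda_Y \) and \( \beta'=\frac12\lambda_Y(\omega+\omega_Y) \), which obey the same bounds as~\( \lambda_Y \).

\section{Graphs in a flat orbifold}
\label{sec:graphs}

\subsection{The orbifold}

Fix \( a_0,\dots,a_3>0 \). Let \( T \) be the flat four-torus in which \( \nu_i \) has period \( 4a_i \) and \( \mu \) has period~\( 2a_0 \). The involutions
\begin{equation*}
\alpha_i\colon(\nu_i,\nu_j,\nu_k,\mu)\mapsto(\nu_i,-\nu_j,2a_k-\nu_k,-\mu)
\end{equation*}
of \( T \) generate a group \( G\cong\bZ_2^3 \), and we put \( B=T/G \). The fixed set \( O_i \) of \( \alpha_i \) consists of the eight circles
\begin{equation*}
\nu_j\in2a_j\bZ,\qquad\nu_k\in a_k+2a_k\bZ,\qquad\mu\in a_0\bZ.
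\end{equation*}
The three sets \( O_i \) are disjoint, and the other non-trivial elements of \( G \) act freely. Write \( O=O_1\cup O_2\cup O_3 \).

We let \( \alpha_i \) act on \( T^3 \), and on its Lie algebra~\( \lt \), by inverting the \( i \)th factor. The forms \( d\mu \), \( d\nu_i \), \( \theta_i \) then transform by the seven non-trivial characters of~\( G \). The invariant monomials in them are \( 1 \), the volume form, and the fourteen monomials occurring in \( \varphi[0] \) and~\( \psi[0] \).

The products \( \alpha_j\alpha_k \) fix \( \mu \) and act on the \( \nu \)-torus by screw motions. The quotient is the flat Hantzsche--Wendt manifold~\( N \), and \( N\times(0,a_0) \) is a dense open subset of~\( B \). The circles of \( O_i \) project to one closed geodesic \( c_i\subset N \) of length~\( 4a_i \). The screw axes \( \nu_j\in a_j+2a_j\bZ \), \( \nu_k\in2a_k\bZ \) project to two closed geodesics \( \gamma_i,\gamma_i' \) of length~\( 2a_i \). The holonomy of \( N \) acts on \( e_i \) and on \( n_i \) by the same sign, and we write \( \bZ_{(i)} \) for the corresponding local system of integers.

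\subsection{Admissible graphs}

The following local conditions are those satisfied by the image of the singular orbits in a toric \( \G_2 \)-manifold~\cite[\S4]{MS}.

\begin{definition}
A \emph{toric graph} is a finite embedded trivalent graph \( \Gamma\subset N\times(0,a_0) \) with the following properties.
\begin{enumerate}
\item Each component lies in a level set of~\( \mu \).
\item Each edge \( e \) is straight and parallel to a primitive vector \( u_e\in\bZ^3 \). Closed geodesics without vertices are allowed.
\item At each vertex the three outgoing primitive vectors sum to zero, and two of them are part of a basis of~\( \bZ^3 \).
\end{enumerate}
\end{definition}

Orient each edge by \( u_e \), weight it by the \( i \)th component of \( u_e \), and project to~\( N \). This gives a one-cycle \( z_i \) with coefficients in~\( \bZ_{(i)} \). We regard \( c_i \), \( \gamma_i \) and \( \gamma_i' \) as such cycles in the same way. The \emph{period} of a two-chain with coefficients in \( \bZ_{(i)} \) is the integral of \( n_i \) over it.

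\begin{definition}
A toric graph is \emph{admissible} if, for \( i=1,2,3 \), there is a two-chain \( C_i \) in \( N \) with coefficients in \( \bZ_{(i)} \) such that
\begin{equation*}
\partial C_i=z_i-4c_i\qquad\text{and}\qquad p_i\coloneqq\int_{C_i}n_i=0.
\end{equation*}
\end{definition}

\subsection{The torus bundle}

Let \( \widetilde\Gamma\subset T \) be the preimage of \( \Gamma \), and put \( \Sigma=\widetilde\Gamma\cup O \).

\begin{proposition}
\label{prop:bundle}
Let \( \Gamma \) be admissible. Over \( T\setminus\Sigma \) there are a divergence-free symmetric matrix \( v \) and a principal \( T^3 \)-bundle \( P \) with a connection \( \theta \) of curvature \( F(v) \), such that \( G \) lifts to \( P \) preserving \( \varphi[v] \) and~\( \psi[v] \).

Near a vertex, along the interior of an edge, and along a circle of~\( O \), the bundle is isomorphic to that of the corresponding model, in such a way that
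\begin{equation}
\label{eq:local}
v=v_*+w,\qquad\theta=\theta_*+\kappa,
\end{equation}
with \( w \) and \( \kappa \) smooth on the base across~\( \Sigma \). Along \( O_i \) the isomorphism takes \( \alpha_i \) to the involution of the model.
\end{proposition}

\begin{proof}
Let \( Z_i \) be the weighted cycle defined by \( \widetilde\Gamma \) as above, minus~\( 4O_i \). We first bound it by a chain. Lift \( C_i \) to the level \( \mu=a_0/2 \). Join its boundary to the part of \( \widetilde\Gamma \) in \( 0<\mu<a_0 \) by strips in the \( \mu \)-direction, and to each circle of \( O_i \) by such a strip with multiplicity two. Adding the image under \( \alpha_1\alpha_2\alpha_3 \) gives an integral chain \( \widetilde C_i \) with boundary~\( Z_i \). It transforms under \( G \) like \( d\nu_i \). The only constant two-forms with this character are the multiples of~\( n_i \). As \( p_i=0 \), every constant two-form therefore has integral zero over~\( \widetilde C_i \).

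Since the \( Z_i \) are boundaries, the right-hand side of
\begin{equation}
\label{eq:poisson}
\Delta v=2\pi\Bigl(\sum_{e\subset\widetilde\Gamma}\frac{u_e\otimes u_e}{\abs{u_e}}\,\delta_e-4\sum_ie_i\otimes e_i\,\delta_{O_i}\Bigr)
\end{equation}
has integral zero. Here \( \delta_e \) and \( \delta_{O_i} \) are the length measures. Let \( v \) be the solution of mean zero. It is symmetric and \( G \)-invariant, and it is divergence-free because the \( Z_i \) are cycles.

Choose the sign of the current \( [\widetilde C_i] \) so that \( F_i(v)-2\pi[\widetilde C_i] \) is closed on~\( T \). This current annihilates constant two-forms, so it is exact. The group \( G \) acts freely on \( T\setminus\Sigma \), and on the quotient \( \widetilde C_i \) is Poincar\'e dual to a twisted integral class of degree two. This is the Euler class of a twisted circle bundle, and by the above the bundle has a connection with curvature \( F_i(v) \). Pulling the three bundles back to \( T\setminus\Sigma \) gives \( (P,\theta) \) and the action of~\( G \).

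In each local model, \( w=v-v_* \) is harmonic across \( \Sigma \) by~\eqref{eq:poisson}, and so is smooth. Near \( \widetilde\Gamma \) the bundle is determined by its Chern classes on linking spheres, which agree with the model. Near a circle of \( O_i \), the chains \( \widetilde C_j \) and \( \widetilde C_k \) vanish, and \( \widetilde C_i \) is a product of the circle with rays. Thus two of the circle bundles are equivariantly trivial, and the third is pulled back from \( (\bR^3\setminus\{0\})/\pm1 \), where it is determined by its degree. This gives the equivariant isomorphism.

Finally, \( d(\theta-\theta_*)=F(w) \) has a smooth local primitive. Removing \( \Sigma \) does not change the first cohomology of a neighbourhood, so \( \theta-\theta_* \) is the sum of a smooth form and an exact form. Along \( O_i \) we average this decomposition over~\( \alpha_i \). A gauge transformation then removes the exact term.
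\end{proof}

\section{Torsion-free structures}
\label{sec:gluing}

Fix an admissible graph and dilate \( T \) and \( \Gamma \) by a large factor~\( R \). The bundle and connection are unchanged, while \( v(x) \) becomes \( R^{-1}v(x/R) \). We write \( \lesssim \) for inequalities up to a constant independent of~\( R \). The decompositions~\eqref{eq:local} now hold on balls and tubes of radius proportional to~\( R \), with
\begin{equation}
\label{eq:small}
\abs{\partial^kw}+\abs{\partial^k\kappa}\lesssim R^{-1-k}.
\end{equation}
For edges, we use these tubes only at distance comparable to \( R \) from the vertices.

Let \( \ell \) be a smooth \( G \)-invariant function comparable to one plus the distance to~\( \Sigma \), with \( \abs{\partial^k\ell}\lesssim\ell^{1-k} \). Where \( \ell \) is large we have \( \abs{\partial^kv}\lesssim\ell^{-1-k} \). Fix \( \delta=1/100 \). Derivative estimates are only needed up to a fixed order.

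\subsection{Gluing in the models}

Complete \( P \) over the edges by collapsing the circles generated by the~\( u_e \). The forms \( \varphi[v] \) and \( \psi[v] \) extend by Lemma~\ref{lem:smooth}. Divide by \( G \), remove the parts over neighbourhoods of a fixed large radius of the vertices and of~\( O \), and insert the cores of the corresponding models. The result is a compact connected seven-manifold \( M=M_\Gamma \), whose diffeomorphism type is independent of~\( R \). We extend \( \ell \) over the cores as a bounded positive function.

Outside the cores put
\begin{equation*}
\varphi=\varphi[v]+\sum d(\chi\beta),\qquad\psi=\psi[v]+\sum d(\chi\beta'),
\end{equation*}
with one term for each vertex and each fixed circle. At a vertex, the function \( \chi \) cuts off from \( 1 \) to \( 0 \) between \( \rho=cR \) and \( \rho=2cR \), for a small constant~\( c \). At a fixed circle it cuts off between \( r=R^{1/2} \) and \( r=2R^{1/2} \).

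On a shell of fixed size around a core, we have
\begin{equation*}
\varphi-\varphi_*=\varphi[v]-\varphi[v_*],\qquad\psi-\psi_*=\psi[v]-\psi[v_*].
\end{equation*}
These differences are closed, and they are \( O(R^{-1}) \) in \( C^k \) by~\eqref{eq:small} and Lemma~\ref{lem:smooth}. We extend them over the core as closed forms of the same size, as follows.

At a vertex the shell retracts to \( S^1\times S^5 \), which has \( H^3=H^4=0 \). We choose primitives of size \( O(R^{-1}) \) and cut them off within the shell.

At a fixed circle, Lemma~\ref{lem:smooth} with \( m=-4 \) shows that the differences extend to smooth forms of size \( O(R^{-1}) \) on the orbifold \( S^1\times T^2\times\bC^2/Q_8 \). We pull them back by a fixed map \( \AH\to\bC^2/Q_8 \) which is the identity outside the shell, contracts the shell radially and sends the core to the origin.

This defines closed forms \( \varphi \) and \( \psi \) on~\( M \). Near any point, \( \varphi \) is within \( O(R^{\delta-1}) \) in \( C^k \) of one of the three models or of flat \( \bR^4\times T^3 \). So for large \( R \) it is a \( \G_2 \)-structure, and its metric \( g \) has bounded geometry uniformly in~\( R \). Moreover, for \( 1\leqslant L\lesssim R \),
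\begin{equation}
\label{eq:volume}
\operatorname{vol}\{\ell\leqslant L\}\lesssim RL^3,\qquad\int_{\ell\leqslant L}\ell^{-2}\lesssim RL.
\end{equation}

\begin{lemma}
\label{lem:error}
The four-form \( E=\Theta(\varphi)-\psi \) satisfies \( \abs{\nabla^kE}\lesssim R^{\delta-1}\ell^{-1-k} \). In particular, \( \norm E_{L^2}\lesssim R^\delta \).
\end{lemma}

\begin{proof}
Where \( \ell \) is bounded, this follows from the comparison with the models. Now suppose \( \ell \) is large. Work in one of the balls or tubes of~\eqref{eq:small}, or in a ball on which \( \ell \) is comparable to \( R \), where we take \( v_*=0 \) and \( \theta_* \) flat.

For \( s\in[0,1] \), let \( (\varphi_s,\psi_s) \) be the forms defined by \( v_*+sw \) and \( \theta_*+s\kappa \), plus \( (d\beta,d\beta') \). The error \( \Theta(\varphi_s)-\psi_s \) vanishes at \( s=0 \). In the coframe \( (d\mu,d\nu,\theta_*+s\kappa) \), the form \( \varphi_s \) equals \( \varphi[0]+O(\ell^{-1}) \). Up to \( O(R^{-1}\ell^{-1}) \), the \( s \)-derivative of \( (\varphi_s,\psi_s) \) is the variation of \( (\varphi[v],\psi[v]) \) at \( v=0 \) in the direction \( (w,\kappa) \). By~\eqref{eq:quadratic}, that variation is tangent to the graph of~\( \Theta \). Hence the error at \( s=1 \) is \( O(R^{-1}\ell^{-1}) \).

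It remains to account for the regions where \( \chi\ne1 \). There the terms involving \( \beta \) and \( \beta' \) are \( O(R^{\delta-1}\ell^{-1}) \) for a vertex, and \( O(\ell^{-3})=O(R^{-1}\ell^{-1}) \) for a fixed circle. In all of these expressions each derivative gains a factor~\( \ell^{-1} \). The \( L^2 \) bound follows from~\eqref{eq:volume}.
\end{proof}

\subsection{Comparing with the flat torus}

Joyce's existence theorem requires the error to be small in~\( L^2 \), which Lemma~\ref{lem:error} just fails to give. We will show instead that the first correction to \( \varphi \) is uniformly small.

Where \( \ell \) is large, identify \( T^3 \)-invariant forms on \( P \) with those on the flat torus \( T\times T^3 \), by replacing \( \theta \) with the product connection. Under this identification the two Hodge stars differ by \( O(\ell^{-1}) \). The two exterior derivatives differ by an algebraic operator of size \( O(\ell^{-2}) \).

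\begin{lemma}
\label{lem:constants}
For each constant \( G \)-invariant four-form \( m \) on \( T\times T^3 \) there is a closed form \( \widetilde m \) on \( M \) such that \( \norm{\widetilde m}_{C^k}\lesssim\abs m \), and \( \abs{\widetilde m-m}\lesssim\abs m\ell^{-1} \) where \( \ell \) is large.
\end{lemma}

\begin{proof}
Consider the seven closed forms
\begin{equation*}
\psi,\qquad\psi[v+e_i\otimes e_i]-\psi[v],\qquad d\mu\,\theta_in_i.
\end{equation*}
The last six extend over the edges and over \( \bC^2/Q_8 \), by Lemma~\ref{lem:smooth} and the identity \( d\mu\,\theta_3n_b=-\varpi_0n_b \). They then extend over the cores as before, with uniform bounds. Up to \( O(\ell^{-1}) \), the seven forms are constant and give a basis of the invariant constant four-forms.
\end{proof}

Let \( \Pi \) be the \( L^2 \)-orthogonal projection onto exact three-forms on~\( M \). Write \( \norm\cdot_C \) for the \( C^{1,1/2} \)-norm and \( \norm\cdot=\norm\cdot_C+\norm\cdot_{L^2} \). We have \( d\Pi\xi=0 \), \( d^*\Pi\xi=d^*\xi \) and \( \norm{\Pi\xi}_{L^2}\leqslant\norm\xi_{L^2} \). Interior Schauder estimates on balls of a fixed radius therefore give
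\begin{equation}
\label{eq:projection}
\norm{\Pi\xi}\lesssim\norm\xi.
\end{equation}

\begin{proposition}
\label{prop:first}
The form \( \xi_0=\Pi{*E} \) satisfies \( \norm{\xi_0}_{L^2}\lesssim R^\delta \) and \( \norm{\xi_0}_C\lesssim R^{-4\delta} \).
\end{proposition}

\begin{proof}
The first bound follows from Lemma~\ref{lem:error}. For the second, put \( L=R^{9/10} \) and \( L'=R^{7/10} \). Use a cut-off function of \( \ell/L \) to write \( E=E_1+E_2 \), with \( E_1 \) supported in \( \{\ell\leqslant2L\} \) and \( E_2 \) in \( \{\ell\geqslant L\} \). By~\eqref{eq:volume},
\begin{equation*}
\norm{E_1}_{L^2}\lesssim R^{\delta-1}(RL)^{1/2}=R^{\delta-1/20}.
\end{equation*}

The form \( E_2 \) is \( T^3 \)-invariant, so we may regard it as a smooth \( G \)-invariant form on \( T\times T^3 \). There it has a flat Hodge decomposition
\begin{equation*}
E_2={*_0d\eta}+d\zeta+m.
\end{equation*}
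The constant term is the mean of \( E_2 \), so \( \abs m\lesssim R^{\delta-2} \). The forms \( \eta \) and \( \zeta \) are obtained from \( E_2 \) by convolution with first derivatives of the Green function of~\( T \). These kernels have \( L^1 \)-norm \( O(R) \), so
\begin{equation*}
\abs{\partial^k\eta}+\abs{\partial^k\zeta}\lesssim R^\delta L^{-1-k}.
\end{equation*}

Let \( \chi' \) be a cut-off function of \( \ell/L' \), equal to \( 0 \) for \( \ell\leqslant L' \) and to \( 1 \) for \( \ell\geqslant2L' \). Transfer \( \chi'\eta \) and \( \chi'\zeta \) to \( M \), and define \( E' \) by
\begin{equation*}
E_2={*d}(\chi'\eta)+d(\chi'\zeta)+\widetilde m+E'.
\end{equation*}
On \( \{\ell\leqslant2L'\} \) we have \( \abs{E'}\lesssim R^\delta/(LL') \). The \( L^2 \)-norm of \( E' \) on this set is thus
\begin{equation*}
\lesssim R^\delta(LL')^{-1}(RL'^3)^{1/2}=R^{\delta-1/20}.
\end{equation*}
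On \( \{\ell\geqslant2L'\} \), the form \( E' \) comes only from \( \widetilde m-m \) and from the differences between the operators on \( M \) and on the flat torus. There \( \abs{E'}\lesssim\ell^{-1}R^\delta/(LL') \), which has \( L^2 \)-norm \( O(R^{\delta-3/5}) \).

The forms \( E_1 \), \( E' \) and \( d(\chi'\eta) \) are all \( O(R^{\delta-1}) \) in~\( C^2 \). Since \( \Pi \) annihilates the Hodge dual of any closed four-form, we get
\begin{equation*}
\xi_0=d(\chi'\eta)+\Pi{*(E_1+E')}.
\end{equation*}
Now~\eqref{eq:projection} gives the result, as \( \delta-1/20=-4\delta \).
\end{proof}

\subsection{Removing the torsion}

We use Joyce's form of the torsion-free equation~\cite[\S10.3]{Joyce}. For a small three-form~\( \xi \),
\begin{equation*}
\Theta(\varphi+\xi)=\Theta(\varphi)-{*\xi}+f\,\Theta(\varphi)+\lambda\wedge\varphi+Q(\xi).
\end{equation*}
Here the function \( f=f(\xi) \) and the one-form \( \lambda \) are given by \( f\varphi=\frac73\pi_1\xi \) and \( \lambda\wedge\varphi=2{*\pi_7\xi} \), and \( Q \) is a smooth pointwise map vanishing to second order. Consider the equation
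\begin{equation}
\label{eq:fixed}
\xi=\Pi{*\bigl(E+f(\xi)E+Q(\xi)\bigr)}.
\end{equation}

Putting \( \xi=\xi_0+\xi' \), this becomes a fixed point problem for the map \( \xi'\mapsto\Pi{*(f(\xi)E+Q(\xi))} \). By~\eqref{eq:projection} and Proposition~\ref{prop:first}, the image of \( 0 \) has norm
\begin{equation*}
\lesssim\norm{\xi_0}_C\bigl(\norm E+\norm{\xi_0}\bigr)\lesssim R^{-3\delta}.
\end{equation*}
On the ball \( \norm{\xi'}\leqslant R^{-2\delta} \), the Lipschitz constant of the map is \( \lesssim\norm E_C+\norm{\xi_0}_C+R^{-2\delta} \), which tends to zero. So for large \( R \) there is a solution of~\eqref{eq:fixed} with \( \norm\xi_C\lesssim R^{-3\delta} \). It satisfies a small quasi-linear perturbation of an equation for \( d+d^* \), and hence is smooth.

The closed structure \( \widetilde\varphi=\varphi+\xi \) is torsion-free by~\cite[Thm.~10.3.7]{Joyce}. We recall the argument. Equation~\eqref{eq:fixed} gives
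\begin{equation*}
d\Theta(\widetilde\varphi)=df\wedge\psi+d\lambda\wedge\varphi.
\end{equation*}
As \( \widetilde\varphi \) is closed, the left-hand side lies in \( \Lambda^5_{14} \) for \( \widetilde\varphi \). Therefore
\begin{equation*}
\abs{df\wedge\psi+\pi_7(d\lambda)\wedge\varphi}\leqslant\epsilon(\abs{df}+\abs{d\lambda}),
\end{equation*}
where \( \epsilon\to0 \) as \( R\to\infty \). In particular \( \abs{df}\lesssim\abs{d\lambda} \). Wedging with \( d\lambda \) and applying Stokes' theorem gives \( \norm{\pi_7d\lambda}_{L^2}^2\lesssim\epsilon\norm{d\lambda}^2_{L^2} \). On the other hand, \( \int d\lambda\wedge d\lambda\wedge\varphi=0 \) says that \( \norm{d\lambda}_{L^2}^2=3\norm{\pi_7d\lambda}_{L^2}^2 \). So \( d\lambda \) and \( df \) vanish.

The torus fibres and the fibres of the cores have bounded diameter, and \( v\to0 \) as \( \ell\to\infty \). After scaling the metric by \( R^{-2} \), the projection to \( B \) is therefore a Gromov--Hausdorff approximation. We have proved:

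\begin{theorem}
\label{thm:existence}
Let \( \Gamma \) be an admissible graph. For all large \( R \), the compact manifold \( M_\Gamma \) carries a torsion-free \( \G_2 \)-structure \( \widetilde\varphi \) with \( \norm{\widetilde\varphi-\varphi}_{C^1}=O(R^{-3/100}) \).

As \( R\to\infty \), the associated metrics, scaled by \( R^{-2} \), converge to the flat orbifold \( B \) in the Gromov--Hausdorff sense. Without scaling, and with base points over a vertex, an interior point of an edge or a fixed circle, they converge in the pointed \( C^1 \) sense to the corresponding model of~\S\ref{sec:models}. \qed
\end{theorem}

\section{Topology in terms of the graph}
\label{sec:topology}

\subsection{Fundamental group}

The group \( \pi_1(M) \) is a quotient of \( \pi_1(P/G) \). Let \( A\leqslant\pi_1(M) \) be the image of \( \pi_1(T^3)=\bZ^3 \). It is a normal subgroup, and the edge directions \( u_e \) of \( \widetilde\Gamma \) map to zero in it. These vectors span \( \bR^3 \), since the source in~\eqref{eq:poisson} has integral zero. So \( A \) is finite.

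As \( \Sigma \) has codimension three, \( \pi_1(M)/A \) is a quotient of the crystallographic group of~\( B \). That group is generated by the lifts of the \( \alpha_i \) which fix a line in~\( \bR^4 \), since products of two such lifts generate the period lattice of~\( T \). By the description of the universal cover of \( \AH \), some loop in the end of \( \AH \) that covers the generator of \( \pi_1((\bR^3\setminus\{0\})/\pm1) \) is contractible in~\( \AH \). Hence each of these generators is trivial in \( \pi_1(M)/A \), and \( \pi_1(M)=A \).

\subsection{Deformations of the graph}

Lift \( \Gamma \) to \( \bR^4 \). An \emph{infinitesimal deformation} consists of a variation \( (\dot a_1,\dot a_2,\dot a_3) \), a displacement \( X_x\in\bR^3 \) of each vertex and a displacement \( X_e\in\bR^3/\bR u_e \) of each edge. We require that \( X_x \) represents \( X_e \) whenever \( x\in e \), and that \( X-\sum_i(\dot a_i/a_i)\nu_ie_i \) is invariant under the crystallographic group. Thus edges move parallel to themselves and the levels of \( \mu \) are fixed.

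These deformations form a finite-dimensional vector space~\( \mathcal D \). Carrying the chains \( C_i \) along gives the derivative of the periods, \( \dot p\colon\mathcal D\to\bR^3 \). The period of a two-cycle is a fixed multiple of \( a_ja_k \), so \( \dot p \) does not depend on the choice of the~\( C_i \). We define
\begin{equation*}
d(\Gamma)=\dim\ker\dot p.
\end{equation*}

\subsection{Betti numbers}

Let \( \widehat M\to T \) be the completion of \( P \) obtained by collapsing a circle over each edge and each circle of~\( O \), and a two-torus over each vertex. Both \( \AH \) and \( \bC^2/Q_8 \) have the real cohomology of a point, so \( H^*(M;\bR)=H^*(\widehat M;\bR)^G \).

For \( x\in T \), let \( S_x\leqslant T^3 \) be the stabiliser, with Lie algebra~\( \mathfrak s_x \). The cohomology of the fibre over \( x \) is \( \mathcal R^q_x=\Lambda^q(\lt/\mathfrak s_x)^* \), and these spaces form a subsheaf \( \mathcal R^q \) of the constant sheaf \( \Lambda^q\lt^* \). By~\eqref{eq:local}, the components of \( \theta \) annihilating \( \mathfrak s_x \) form a smooth connection on the principal bundle \( \widehat M/S_x \) near~\( x \). So the fine sheaves \( \Omega^p_T\otimes\mathcal R^q \) form a complex of invariant forms, with differential determined by \( d\theta=F \). Locally this complex computes the cohomology of the fibres, and hence globally it computes \( H^*(\widehat M;\bR) \). Filtering by \( p \) gives the Leray spectral sequence, whose invariant part has
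\begin{equation*}
E_2^{p,q}=H^p(T;\mathcal R^q)^G.
\end{equation*}

The list of invariant monomials in~\S\ref{sec:graphs} shows that \( H^p(T;\Lambda^q\lt^*)^G \) has dimension one for \( (p,q)=(0,0),(3,0),(1,3),(4,3) \), has dimension three for \( (p,q)=(2,1),(1,2),(3,1),(2,2) \), and vanishes otherwise.

The quotient \( \mathcal S^q=\Lambda^q\lt^*/\mathcal R^q \) is supported on~\( \Sigma \). Along \( O_i \) the involution \( \alpha_i \) acts on it by~\( -1 \), so only \( \Gamma \) contributes to its invariant cohomology. Evaluating a section of \( \mathcal S^1 \) on the \( u_e \) identifies \( H^0(\Gamma;\mathcal S^1) \) with \( H_1(\Gamma;\bR) \). The stalks of \( \mathcal S^1 \) have dimension two at vertices and one along edges. Its Euler characteristic is therefore \( b_1(\Gamma)-b_0(\Gamma) \), and \( H^1(\Gamma;\mathcal S^1) \) has dimension \( b_0(\Gamma) \). The sheaf \( \mathcal S^3 \) is constant on \( \Gamma \), and the generator \( d\mu\,\theta_{123} \) restricts to zero in \( H^1(\Gamma;\mathcal S^3) \).

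The long exact sequences now show that the only terms of total degree \( 2 \), \( 3 \) or~\( 5 \) that can be non-zero are \( E_2^{1,2} \) and
\begin{equation*}
\dim E_2^{1,1}=\dim E_2^{2,3}=b_1(\Gamma),\quad\dim E_2^{3,0}=1,\quad\dim E_2^{2,1}=3+b_0(\Gamma).
\end{equation*}
Furthermore \( E_2^{4,0}=E_2^{4,2}=0 \) and \( E_2^{3,1}=H^3(T;\lt^*)^G \). No differential meets \( E_2^{2,3} \), so \( b_2(M)=b_5(M)=b_1(\Gamma) \). This forces \( d_2\colon E_2^{1,1}\to E_2^{3,0} \) to vanish, and so
\begin{equation}
\label{eq:b3}
b_3(M)=4+b_0(\Gamma)+\dim\ker\bigl(d_2\colon E_2^{1,2}\to E_2^{3,1}\bigr).
\end{equation}

\begin{lemma}
There is an isomorphism \( E_2^{1,2}\cong\mathcal D \) taking \( \ker d_2 \) to \( \ker\dot p \).
\end{lemma}

\begin{proof}
A class in \( E_2^{1,2} \) is represented by \( \vartheta_adX_a \), where \( X\colon\bR^4\to\bR^3 \) is constant near each vertex, and is constant modulo the direction of the line near each edge or fixed line. By invariance, the mean of \( dX \) is a diagonal matrix, whose entries we call \( \dot a_i/a_i \). There is a unique choice of the additive constant for which \( X-\sum_i(\dot a_i/a_i)\nu_ie_i \) is invariant. Restricting \( X \) to the graph then gives an element of~\( \mathcal D \). Every element arises, by a partition of unity. The element is zero exactly when \( X \) is a global section of \( \Omega^0_T\otimes\mathcal R^2 \), that is, when the class is zero.

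For \( \{i,j,k\}=\{1,2,3\} \) in any order, put
\begin{equation*}
A_{ij}=\varepsilon_{ijk}\int_TF_i\,dX_j\,d\nu_k.
\end{equation*}
The image of our class under \( d_2 \) is represented by \( \varepsilon_{abc}F_b\theta_cdX_a \). Pairing the coefficient of \( \theta_1 \) with \( d\nu_1 \) shows that its first component is \( \pm(A_{23}+A_{32}) \). As \( F_1-2\pi[\widetilde C_1] \) is exact, the number
\begin{equation*}
\dot p_1=\int_{C_1}(dX_2\,d\nu_3+d\nu_2\,dX_3)
\end{equation*}
is a fixed non-zero multiple of \( A_{12}+A_{13} \). Finally, \eqref{eq:exact} holds for currents on~\( T \). Pairing it with \( dX_2 \) and \( dX_3 \) gives \( A_{12}+A_{32}=0=A_{13}+A_{23} \). So the first component of \( d_2 \) vanishes if and only if \( \dot p_1 \) does, and likewise for the other two.
\end{proof}

A compact torsion-free \( \G_2 \)-manifold has holonomy \( \G_2 \) precisely when its fundamental group is finite~\cite[Prop.~10.2.2]{Joyce}. Together with~\eqref{eq:b3}, this gives:

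\begin{theorem}
\label{thm:topology}
For an admissible graph \( \Gamma \), the group \( \pi_1(M_\Gamma) \) is a quotient of the finite group \( \bZ^3/\langle u_e:e\subset\widetilde\Gamma\rangle \). The metrics of Theorem~\ref{thm:existence} have holonomy equal to~\( \G_2 \), and
\begin{equation*}
b_2(M_\Gamma)=b_1(\Gamma),\qquad b_3(M_\Gamma)=4+b_0(\Gamma)+d(\Gamma).
\end{equation*}
\qed
\end{theorem}

\section{Explicit examples}
\label{sec:examples}

We describe connected graphs in \( N \) and place different components at different levels of~\( \mu \). Write \( z\sim z' \) if \( z-z' \) bounds a chain of period zero. Moving a line parallel to itself gives
\begin{equation}
\label{eq:relations}
2\gamma_i\sim c_i\sim2\gamma_i'.
\end{equation}
The inversion \( \iota(\nu)=-\nu \) descends to \( N \), preserves \( c_i \) as a set and exchanges \( \gamma_i \) with~\( \gamma_i' \). If a graph has cycles \( z_i \), then its image under \( \iota \) has cycles \( -\iota_*z_i \). Since \( \iota^*n_i=n_i \), inversion changes the sign of the periods.

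\subsection{Circles and Laves graphs}

\begin{example}
Take four copies of each~\( c_i \). Each circle has two transverse displacements, so \( d(\Gamma)=3+24 \) and \( (b_2,b_3)=(12,43) \), as for the first example in~\cite{Joyce96}. By~\eqref{eq:relations}, any copy of \( c_i \) may be replaced by two copies of the rigid geodesic~\( \gamma_i \). This gives \( (12+m,43-m) \) for \( 0\leqslant m\leqslant12 \).
\end{example}

\begin{example}
Let \( a_1=a_2=a_3=1 \). From \( (\frac12,\frac12,\frac12) \) draw the three segments in the directions \( e_k-e_j \) to the lines \( \nu_j=0 \), \( \nu_k=1 \). Repeated half-turns about these lines generate the Laves graph. Its image in \( N \) has two vertices and three edges, and its cycle \( z_i \) is homotopic to~\( \gamma_i \). Four copies, together with their four images under~\( \iota \), are therefore admissible.

For fixed \( a_i \), split a deformation of one copy into parts that are even and odd under the half-turns. The displacement \( X \) of the initial vertex satisfies \( X_j+X_k=0 \) for all \( i \) in the first case, and \( X_i=0 \) for all \( i \) in the second. So the graph is rigid, and it follows a variation of the \( a_i \) in a unique way. The periods continue to cancel. Hence \( d(\Gamma)=3 \) and \( (b_2,b_3)=(16,15) \).
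\end{example}

\subsection{A net of skew hexagons}

Consider the box \( W=\prod_i[0,a_i] \). Let \( r_i \) and \( r_i' \) be the half-turns about its edges parallel to \( e_i \) through \( 0 \) and through \( (a_1,a_2,a_3) \), respectively. They generate a group \( \mathcal H \), consisting of \( 1,r_1,r_2,r_3 \) composed with the translations \( (2m_1a_1,2m_2a_2,2m_3a_3) \) for integers \( m_i \) of even sum. It contains \( \pi_1(N) \) as a normal subgroup. The quotient is \( \{1,r_1,r_2,r_3\} \), and in this quotient
\begin{equation}
\label{eq:classes}
r_1'=r_3,\qquad r_2'=r_1,\qquad r_3'=r_2.
\end{equation}

Choose \( s,t>0 \) with \( s+t<\min_ia_i \). The six edges of the smaller box \( \prod_i[s,a_i-t] \) that avoid its lowest and highest corners form a skew hexagon. Join each vertex with \( \nu_j=\nu_k=s \) to the axis of \( r_i \) by a leg in the direction \( -e_j-e_k \). Join the opposite vertex to the axis of \( r_i' \) by a leg in the direction \( e_j+e_k \). The images of \( W \) under \( \mathcal H \) have disjoint interiors, and each half-turn continues a leg in a straight line. So the \( \mathcal H \)-orbit of this figure projects to a connected toric graph \( \Lambda(s,t) \) in~\( N \). It has four hexagons, \( 24 \) vertices and \( 36 \) edges, whence \( b_1=13 \).

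The cycle \( z_1 \) crosses \( W \) in two strands, which the half-turns continue to helices. One helix winds around the line \( \nu_2=0 \), \( \nu_3=a_3 \), and the other around \( \nu_2=a_2 \), \( \nu_3=0 \). Their projections to the \( (\nu_2,\nu_3) \)-plane are rectangles of area \( 4st \) with opposite orientations. In the \( \nu \)-torus there are four helices of each kind, one around each lift of \( c_1 \), \( \gamma_1 \) and~\( \gamma_1' \). Contracting them to their axes, and arguing likewise in the other directions, gives
\begin{equation}
\label{eq:class-hexagon}
z_i\sim c_i+\gamma_i+\gamma_i'.
\end{equation}

We next find the deformations with the \( a_i \) fixed. They decompose under the four characters \( \tau \) of \( \mathcal H/\pi_1(N) \), and each summand is determined by its effect on one hexagon. A deformation of the hexagon moves the lower and upper faces of the smaller box inwards, by amounts \( x_i \) and~\( y_i \). The leg meeting the axis of \( r_i \) then moves by \( -y_i \) along the axis and by a multiple of \( x_j-x_k \) across it. The half-turn preserves the first displacement and reverses the second. The same holds for \( r_i' \) with \( x \) and \( y \) exchanged. So the matching conditions are
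\begin{align}
x_j&=x_k\quad\text{if \( \tau(r_i)=1 \),}&y_i&=0\quad\text{if \( \tau(r_i)=-1 \),}\label{eq:match-a}\\
y_j&=y_k\quad\text{if \( \tau(r_i')=1 \),}&x_i&=0\quad\text{if \( \tau(r_i')=-1 \).}\label{eq:match-b}
\end{align}
For trivial \( \tau \), the solutions are the variations of \( s \) and~\( t \). For non-trivial \( \tau \), say with \( \tau(r_1)=1 \), equation~\eqref{eq:classes} gives \( x_2=x_3 \), \( y_2=y_3=0 \), \( y_3=y_1 \) and \( x_1=x_3=0 \). This has only the zero solution.

\begin{example}
By \eqref{eq:relations} and~\eqref{eq:class-hexagon}, two graphs \( \Lambda(s,t) \) and \( \Lambda(s',t') \) at different levels form an admissible graph, for all values of the parameters. Thus \( d(\Gamma)=3+4 \), and \( M_\Gamma \) is simply-connected with \( (b_2,b_3)=(26,13) \).
\end{example}

\subsection{A manifold that is not a twisted connected sum}

Now place \( \Lambda(s,t) \) and \( \iota\Lambda(s',t) \) at the \emph{same} level. They occupy different boxes, and meet only at the six points of \( N \) represented by \( \pm(a_i-t)e_i \). At such a point two legs cross, with directions \( e_j+e_k \) and \( e_j-e_k \). Replace a neighbourhood of each crossing by a small square in the same plane, with sides parallel to \( e_j \) and~\( e_k \) and corners on the four half-legs. The result is a connected toric graph \( \Gamma \) with \( 72 \) vertices and \( 108 \) edges, so \( b_1(\Gamma)=37 \).

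Inserting a square in a plane \( \nu_i=\text{constant} \) leaves \( z_i \) unchanged. It changes \( z_j \) and \( z_k \) by boundaries in that plane, on which \( n_j \) and \( n_k \) vanish. So \( \Gamma \) is admissible, by \eqref{eq:relations} and~\eqref{eq:class-hexagon}. From now on take \( s=s' \) and squares of equal size, so that \( \Gamma \) is invariant under \( \mathcal H \) and~\( \iota \).

\begin{lemma}
This graph has \( d(\Gamma)=17 \).
\end{lemma}

\begin{proof}
First fix the \( a_i \) and a character~\( \tau \). Let \( (x,y) \) and \( (x',y') \) describe the hexagons in \( W \) and \( \iota W \). Both pairs satisfy~\eqref{eq:match-b}. Condition~\eqref{eq:match-a} is replaced by the requirement that the legs fit the square on the axis of~\( r_i \).

If \( \tau(r_i)=1 \), the square may move along the axis and become a centred rectangle. The conditions are
\begin{equation*}
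y_i=\tau(r_j)\,y_i',\qquad x_j-x_k=\tau(r_j)(x_j'-x_k'),
\end{equation*}
and the size of the square remains free. If \( \tau(r_i)=-1 \), the square can only be translated within its plane. Then \( y_i=y_i'=0 \), and the translation is determined by the legs without further conditions.

For trivial \( \tau \), this leaves one parameter in \( (y,y') \), four in \( (x,x') \) and three sizes. For non-trivial \( \tau \) with \( \tau(r_1)=1 \), we get \( y=y'=0 \), \( x_1=x_3=x_1'=x_3'=0 \) and \( x_2=-x_2' \), with one free size. Including the variations of the \( a_i \), we find \( \dim\mathcal D=8+3\cdot2+3=17 \).

It remains to show that \( \dot p=0 \). For fixed \( a_i \) we have \( \dot p_i=\int_{z_i}X\hook n_i \). This is \( \mathcal H \)-invariant, so it vanishes on the summands with non-trivial~\( \tau \). The remaining deformations are spanned by the variation of \( s' \), which preserves admissibility, and by those with \( x=x' \), which preserve the symmetry~\( \iota \). Along the latter, \( C_i+\iota_*C_i \) is a two-cycle with period~\( 2p_i \). This period is a fixed multiple of \( a_ja_k \) and is initially zero, so it stays zero.
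\end{proof}

Hence \( M_\Gamma \) is simply-connected with \( (b_2,b_3)=(37,22) \). We compare it with twisted connected sums in the sense of~\cite{CHNP}. Such a sum is made from two building blocks~\( Z_\pm \). A block is a smooth projective threefold \( Z \) fibred over \( \bP^1 \), with a smooth K3 fibre \( S \) that is an anticanonical divisor. The image \( N_Z \) of \( H^2(Z;\bZ) \) in \( H^2(S;\bZ) \) is a primitive sublattice of the Picard lattice. Put \( k(Z)=b_2(Z)-1-\rk N_Z \).

\begin{lemma}
\label{lem:block}
If \( \rk N_Z=20 \), then \( k(Z)\geqslant10 \).
\end{lemma}

\begin{proof}
All smooth fibres have Picard rank \( 20 \), so the period map is constant and the fibration is isotrivial. Its monodromy group consists of automorphisms of \( S \) acting trivially on~\( N_Z \). It acts faithfully by rotations on the transcendental lattice, and trivially on the discriminant group. For a non-trivial element \( \sigma \), the discriminant of that lattice thus divides \( \det(\sigma-1) \). An even positive definite lattice of rank two has discriminant at least~\( 3 \), so the group is cyclic of order \( n\leqslant3 \). Hence \( Z \) is birational over \( \bP^1 \) to \( (S\times C)/\bZ_n \), for a cyclic cover \( C\to\bP^1 \).

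There is a three-form \( \Omega \) on \( Z \) with a simple pole along \( S \) and no other zeros or poles. This excludes \( n=1 \), because no one-form on \( \bP^1 \) has just one simple pole. So the cover has at least two branch points.

Over a disc about a branch point, \( \Omega \) generates the module of holomorphic three-forms. This module is a birational invariant, and it consists of the invariant forms on the corresponding part of \( S\times C \). Up to a unit, then, \( \Omega=\zeta^m\omega_S\wedge d\zeta \). Here \( \omega_S \) is the holomorphic two-form, \( \zeta \) is a local coordinate on \( C \), and \( 0\leqslant m\leqslant n-2 \).

Consider a curve in \( S \) fixed pointwise by \( \bZ_n \). If \( m=0 \), the quotient has a transverse \( A_{n-1} \)-singularity along it. If \( m=1 \), the transverse singularity is \( \frac13(1,1) \). In both cases the minimal resolution has an exceptional divisor along which \( \Omega \) has order zero. Since \( Z \) is smooth, \( \Omega \) vanishes along every divisor that is exceptional over \( Z\setminus S \). So each fixed curve gives a distinct component of the fibre of~\( Z \).

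Let \( q=\sum(1-\text{genus}) \), summed over the fixed curves. For \( n=2 \) the Lefschetz formula gives \( 2q=20 \). For \( n=3 \) there are \( q+3 \) isolated fixed points~\cite{AS}, and the Lefschetz formula gives \( 3q+3=21 \). So there are at least six fixed curves, and \( Z \) has two fibres with at least six components each. Their classes restrict to zero on \( S \), and span a space of dimension at least \( 10 \) modulo~\( [S] \).
\end{proof}

Write \( N_\pm \) for the lattices of the two blocks inside the K3 lattice, and put \( k=k(Z_+)+k(Z_-) \). By~\cite[\S4]{CHNP}, the twisted connected sum has
\begin{align*}
b_2&=\rk(N_+\cap N_-)+k,\\
b_3&\geqslant23-\rk(N_++N_-)+\rk(N_+\cap N_-^\perp)+\rk(N_-\cap N_+^\perp)+k.
\end{align*}
The three K\"ahler classes of the matching hyperK\"ahler structure show that \( N_+\cap N_-^\perp \), \( N_-\cap N_+^\perp \) and \( (N_++N_-)^\perp \) are non-zero. Therefore
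\begin{equation*}
b_2-b_3\leqslant\rk N_++\rk N_--25.
\end{equation*}
If \( (b_2,b_3)=(37,22) \), then both lattices must have rank~\( 20 \). Their intersection then has rank at least \( 19 \), so \( k\leqslant18 \). This contradicts Lemma~\ref{lem:block}, and we conclude:

\begin{theorem}
There is a compact simply-connected seven-manifold with holonomy equal to \( \G_2 \) and Betti numbers \( b_2=37 \), \( b_3=22 \). It is not homotopy equivalent to any twisted connected sum. \qed
\end{theorem}

\end{document}
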